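\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{invariant}[theorem]{Invariant}
\newcommand{\dist}{\mathbf{dist}}
\newcommand{\depth}{\mathrm{depth}}
\newcommand{\Col}{\mathrm{Col}}

\title{Exact Shortest Paths after Many Failures:\\ Almost-Optimal Time, Space and Label Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how to preprocess a directed graph with $n$ vertices and real edge weights so that shortest paths can be restored quickly after any $f$ vertices and edges are deleted. This batch deletion problem underlies the worst-case algorithms for dynamic All-Pairs Shortest Paths. Near-optimal solutions are known for $f\le 2$ [SODA '09]. For $f\ge\log n$ and general weights, we know of no polynomial-size structure that returns even one distance in truly subquadratic time. Writing $\Lambda=2^{O(\sqrt{\log n\log(f+1)})}$, which is $n^{o(1)}$ whenever $f=n^{o(1)}$, we prove:
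\begin{itemize}
\item There is a data structure of size $n^2\Lambda$ that restores exact distances in time $\Lambda$ \emph{per destroyed shortest path}. In particular, it returns a whole shortest path tree from any source in time $n\Lambda$. It is built in time $n^4\Lambda$ and, with high probability, is correct for all batches simultaneously.
\item Every vertex $x$ has a subgraph $H_x$ of in-degree at most $\Lambda$ such that, after any batch of deletions, the subgraphs of the source and of the failed elements together contain a shortest path tree. This gives exact fault-tolerant distance labels of $n\Lambda$ words. Without any failures, $\Omega(n)$ bits are already necessary.
\item For such subgraphs, the factor $\Lambda$ is optimal up to the constant in the exponent when $\log n\le f\le n^{1/50}$.
\end{itemize}
\end{abstract}

\pagebreak

\section{Introduction}

When a few vertices of a graph are deleted, some shortest paths are destroyed and the others remain shortest. Ideally, one would pay only for the destroyed paths, and would store little more than the distance matrix in order to do so. We show that both goals can be met up to subpolynomial factors.

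\paragraph{The problem.} We are given a directed graph $G=(V,E,w)$ with $n$ vertices, real weights and no negative cycle, and an integer $1\le f<n$. A \emph{batch} is a set $D$ of at most $f$ vertices and edges. After preprocessing $G$, we receive a batch $D$ and a source $s\notin D$, and have to report the distances from $s$ in $G\setminus D$. Such a structure is also called a distance sensitivity oracle. In the \emph{labeling} version, the structure is divided into one label per vertex and edge, and a query may read only the labels of its own arguments.

\paragraph{Related Work.} Demetrescu and Italiano \cite{DI04} maintain all distances under vertex updates in $\tilde O(n^2)$ amortized time. Worst-case bounds have been obtained by a reduction to batch deletions \cite{Tho05,ACK17,PW20,CZ23}, leading to the $\tilde O(n^{2.5})$ bound of Mao \cite{Mao24}. Our starting point is the work of Probst Gutenberg and Wulff-Nilsen \cite{PW20}, who first achieved truly subcubic update time in $\tilde O(n^2)$ space. They repair a destroyed path of $h$ hops by trying $O(n/h)$ separator vertices, and they set aside congested vertices so that few short paths are destroyed. All of these structures spend $\Omega(n^2)$ time on a batch, even if only one source is of interest.

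For one failure \cite{DTCR08,BK09} and for two failures \cite{DP09}, there are oracles of size $\tilde O(n^2)$ that return any distance in $O(\log n)$ time. For more failures, the known exact oracles each give up something substantial.
\begin{itemize}
\item Weimann and Yuster \cite{WY13} allow $f=O(\log n/\log\log n)$, with query time $n^{2-\Theta(1/f)}$ for a single distance.
\item Harada and Terao \cite{HT26} allow real weights and have constant query time for fixed $f$, but their all-pairs structure takes $O(n^{f+2})$ time to build.
\item Algebraic oracles allow polynomially many failures, but need small integer weights. The bounds of van den Brand and Saranurak \cite{BS19} grow linearly with the largest weight. On unweighted graphs, Karczmarz and Sankowski \cite{KS23} return one distance in time $n\cdot\mathrm{poly}(f,\log n)$.
\item Duan and Ren \cite{DR22} and Dey and Gupta \cite{DG24} have fast queries for constant $f$, the latter in near-quadratic space for polynomial integer weights. Both handle only edge failures in undirected graphs, and their query times are at least exponential in $f$.
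\end{itemize}

Exact distance labels need $\Omega(n)$ bits without failures \cite{GPPR04}. For $f$ edge failures in undirected unweighted graphs, Bodwin and Parter \cite{BP21} give labels of $\tilde O(n^{2-1/2^{f-1}})$ bits. The representation in \cite{KS23} appears to yield near-linear labels for unweighted graphs. For directed graphs with general weights and $f\ge3$, we know of no truly subquadratic labels. Constant-factor approximations in undirected graphs are treated in \cite{HLRS26,Long26}.

One natural approach is to store, for each source, a sparse subgraph that works for every batch. For reachability, $\Theta(2^fn)$ edges is the right bound \cite{BCR16}. For weighted distances the approach fails, since one pair of vertices and two failures can force $\Omega(n^2)$ edges \cite{BGPV17}.

\paragraph{Our results.} Throughout, $\Lambda$ stands for a quantity of the form
\[
\Lambda=2^{O\left(\sqrt{\log n\,\log (f+1)}\right)},
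\]
where the constant may change between occurrences. Thus $\Lambda=n^{o(1)}$ for $f=n^{o(1)}$. Moreover, for every $\epsilon>0$ we have $\Lambda=O(n^{\epsilon})$ for all $f$ up to $n^{\Omega(\epsilon^2)}$.

Fix a shortest path tree $T_s$ of $G$ for every source $s$. A batch $D$ \emph{destroys} the pair $(s,v)$ if the path to $v$ in $T_s$ contains an element of $D$.

\begin{theorem}\label{thm:ds}
In time $n^4\Lambda$ one can build a data structure of size $n^2\Lambda$ that, with high probability, has the following property for all sources $s$ and batches $D$ simultaneously. If $D$ destroys $k$ pairs $(s,v)$, the structure returns their distances in $G\setminus D$, and the changes that turn $T_s$ into a shortest path tree of $G\setminus D$, in worst-case time $(k+1)\Lambda$.
\end{theorem}

So one source costs at most $n\Lambda$ time, and the whole distance matrix is restored in time $(n+k)\Lambda$ if $k$ pairs are destroyed in total. Up to the factor $\Lambda$, the time is that of writing down one value per destroyed pair, and the space is that of the distance matrix. Queries use no randomness, so they may be chosen by an adversary who sees the entire structure.

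Theorem \ref{thm:ds} rests on a structural fact: the quadratic lower bound of \cite{BGPV17} disappears once the failed elements contribute edges too. Let $V(D)$ consist of the vertices in $D$ and the endpoints of the edges in $D$.

\begin{theorem}\label{thm:subgraphs}
There are subgraphs $H_x\subseteq G$, one for each $x\in V$ and each of maximum in-degree at most $\Lambda$, such that for every batch $D$ and source $s\notin D$, the graph
\[
\bigcup_{x\in V(D)\cup\{s\}}H_x
\]
contains a shortest path tree from $s$ in $G\setminus D$. A Monte-Carlo algorithm finds them in time $n^4\Lambda$.
\end{theorem}

This gives labels of almost-optimal size, which also support edge insertions and weight changes.

\begin{theorem}\label{thm:labels}
There are vertex labels of $n\Lambda$ words with the following property. Let $G'$ arise from $G$ by deleting a batch $D$ and then inserting at most $f$ edges, and assume that $G'$ has no negative cycle. Given the updates and the labels of $s$, of $V(D)$ and of the heads of the inserted edges, all distances from $s$ in $G'$ can be computed in time $n\Lambda$.
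\end{theorem}

One might expect that $\Lambda$ can be replaced by $\mathrm{poly}(f,\log n)$ in Theorem \ref{thm:subgraphs}. It cannot, even for reachability.

\begin{theorem}\label{thm:lower}
Let $n$ be sufficiently large and $\log n\le f\le n^{1/50}$. There is an $n$-vertex DAG $G$ with the following property. Suppose that subgraphs $H_x$ are such that, for every set $D$ of at most $f$ vertices and every $s\notin D$, the source $s$ reaches the same vertices in $(\bigcup_{x\in D\cup\{s\}}H_x)\setminus D$ as in $G\setminus D$. Then some $H_x$ has $n\cdot2^{\Omega(\sqrt{\log n\log f})}$ edges.
\end{theorem}

Our results have two limitations. A query for a single pair may take as long as a query for the whole tree. Also, the preprocessing is too slow to improve fully-dynamic update times by periodic rebuilding.

\paragraph{Our Techniques.} We fix a target $v$ and look only for the last edge of the new shortest path to $v$. Treating the in-edges of each vertex separately is standard for fault-tolerant subgraphs \cite{BCR16}. Call the in-neighbors of $v$ \emph{colors}. We give each vertex a short list of colors, so that the correct color is always listed by the source or by one of the failures.

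For an example, take a path $s=x_k\to x_{k-1}\to\dots\to x_1$ where each $x_i$ has an exit to its own color $c_i$, and later exits are cheaper. Every color is needed for some batch, so $s$ cannot list them all. However, deleting $x_i$ makes $c_{i+1}$ the answer, and $x_i$ can list that. The difficulty is that a vertex may lie on many such paths, and the other failures decide which of them matters.

We grow a region backwards from each color. As in \cite{PW20}, we control congestion, but we count the \emph{colors} at a vertex and not the paths through it. If congestion is small, then $f$ failures can block only a few colors, so all regions can be extended by one hop. This multiplies the congestion by about $f$.

The main step brings the congestion back down. If a vertex $z$ lies in many regions and its path uses an expensive color, then all cheaper colors are blocked. Hence some failed vertex shares many colors with $z$. That vertex can predict the expensive color by looking at the vertices whose color sets resemble its own. We remove $z$ from a region whenever this prediction is certain to work, and show that little congestion remains.

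Doing this after each of $n$ hops would produce $n$ lists per vertex. We instead arrange the steps in a shallow recursion in which every step is attempted twice as often as necessary. A path then either gets through to its source, or is predicted so often that a small random sample of the lists catches it.

\section{Preliminaries}\label{sec:prelim}

Graphs have no loops or parallel edges, and logarithms are binary. A word holds a real weight or $O(\log n)$ bits, and weights are only added, subtracted and compared. With high probability means with probability at least $1-n^{-\gamma}$, for any fixed $\gamma>0$.

By Johnson's reweighting \cite{Joh77}, we can compute in $O(n^3)$ time a potential $p$ with $w(a,b)+p(a)-p(b)\ge0$ on every edge $(a,b)$. This changes the weight of every $s$-to-$v$ path by the same amount. We may therefore assume that weights are non-negative.

The \emph{length} of a walk is the pair (weight, number of edges). Lengths are added coordinatewise and compared lexicographically. Every cycle has positive length, so a walk of minimum length is a simple path. We identify $V$ with $\{1,\dots,n\}$.

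We use the parameters
\begin{gather*}
\ell=\left\lceil\sqrt{\frac{\log n}{\log(f+1)}}\,\right\rceil,\qquad K=\lceil n^{1/\ell}\rceil,\qquad \tau=(f+1)^\ell,\\
M_0=1+2\ell K\tau,\qquad M=(f+1)M_0+1 .
\end{gather*}
For $\rho=\sqrt{\log n\log(f+1)}$ we have $\log(f+1)\le\rho$, $(\log n)/\ell\le\rho$ and $\ell\le\ell\log(f+1)\le2\rho$. Hence any fixed polynomial in $f$, $\log n$, $2^\ell$, $K$, $\tau$ and $M$ is at most $\Lambda$.

\section{The Framework}\label{sec:framework}

In this section we fix a target $v$ and put $U=V\setminus\{v\}$. The \emph{colors} are the in-neighbors of $v$.

A \emph{scenario} $I=(s,D)$ consists of a batch $D$ and a source $s\in U$ such that $s,v\notin D$ and $s$ reaches $v$ in $G\setminus D$. Among the $s$-to-$v$ paths of minimum length in $G\setminus D$, fix one whose vertex before $v$ is smallest. We call this vertex the \emph{color} of $I$, and we write $P_I$ for the path with $v$ removed.

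Each element of $D$ defines one \emph{blocker} of $I$. A deleted vertex is itself a blocker. For a deleted edge $(a,b)$, the blocker is $b$ if $b\ne v$, and $a$ otherwise. The \emph{terminals} of $I$ are its source and its blockers. So $I$ has at most $f$ blockers and at most $f+1$ terminals, and all of them lie in $U\cap(V(D)\cup\{s\})$.

A family of color lists $L(x)$, $x\in U$, \emph{covers} $I$ if the color of $I$ lies in $L(x)$ for some terminal $x$ of $I$. The rest of the section proves the following lemma.

\begin{lemma}\label{lem:lists}
In time $n^3\Lambda$ we can compute lists of size at most $\Lambda$ that cover all scenarios with probability at least $1-n^{-\gamma-1}$.
\end{lemma}

Scenarios appear only in the analysis. The algorithm never enumerates them.

\subsection{Regions and Congestion}

A \emph{system} $\Gamma$ assigns to each color $c$ a set $R_c\subseteq U$, its \emph{region}. Let $\Col(z)=\{c: z\in R_c\}$. The \emph{congestion} of $\Gamma$ is $\max_{z}|\Col(z)|$. Unions of systems are taken color by color, so the congestion of a union is at most the sum of the congestions.

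A \emph{$c$-route} from $z\in U$ is a path in $G$ from $z$ to $v$ with last edge $(c,v)$, such that $c$ and all vertices strictly between $z$ and $v$ lie in $R_c$. Let $\delta(z,c)$ be the minimum length of a $c$-route from $z$, or $\infty$ if there is none. We order the colors with finite $\delta(z,c)$ by this value, breaking ties in favor of the smaller color. We call this the \emph{order at $z$}.

For a scenario $I$ of color $c$, let $\depth_\Gamma(I)$ be the number of vertices in the longest suffix of $P_I$ that lies in $R_c$. If all of $P_I$ lies in $R_c$, we put $\depth_\Gamma(I)=\infty$. Enlarging the regions never decreases a depth.

The next lemma is the only place in this section where we use the optimality of $P_I$.

\begin{lemma}\label{lem:block}
Let $I$ be a scenario of color $c$ with $\depth_\Gamma(I)\ge1$. Let $z$ be a vertex of $P_I$ such that all later vertices of $P_I$ lie in $R_c$. Then $\delta(z,c)$ is finite, and every color that precedes $c$ at $z$ belongs to $\Col(x)$ for some blocker $x$ of $I$.
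\end{lemma}
\begin{proof}
Let $I=(s,D)$. The part of $P_I$ from $z$ on, followed by $(c,v)$, is a $c$-route. So $\delta(z,c)$ is at most its length.

Let $c'$ precede $c$ at $z$, and let $Q$ be a $c'$-route from $z$ of length $\delta(z,c')$. Follow $P_I$ from $s$ to $z$, and then follow $Q$. This walk is shorter than the path chosen for $I$, or it is equally long and $c'<c$. In either case it cannot exist in $G\setminus D$, so $Q$ contains an element of $D$.

If that element is a vertex, it lies strictly between $z$ and $v$, because $z,v\notin D$. If it is an edge, its blocker lies strictly between $z$ and $v$ or equals $c'$. In all cases the blocker lies in $R_{c'}$.
\end{proof}

The procedure $\textsc{Grow}(\Gamma)$ computes the orders for $\Gamma$. Then, for every $z\in U$, it adds $z$ to the regions of the first $fM_0+1$ colors in the order at $z$, or to all of them if there are fewer.

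\begin{lemma}\label{lem:grow}
If $\Gamma$ has congestion at most $M_0$, then $\textsc{Grow}(\Gamma)$ has congestion at most $M$. Every finite positive depth increases by at least one.
\end{lemma}
\begin{proof}
The new congestion is at most $M_0+fM_0+1=M$. Let $I$ have color $c$ and finite positive depth, and let $z$ be the last vertex of $P_I$ outside $R_c$. By Lemma \ref{lem:block}, at most $fM_0$ colors precede $c$ at $z$. So $z$ is added to $R_c$.
\end{proof}

\subsection{Reducing Congestion}

Algorithm \ref{alg:compress} reduces the congestion from $M$ to $\tau$, and it produces lists that cover every scenario harmed in the process. It runs in $\ell$ rounds, with thresholds
\[
a_0=0,\qquad a_{j+1}=fa_j+1,\qquad \theta_j=\frac{n}{K^{j+1}M}.
\]
By induction, $a_j\le(f+1)^j$. For $0\le j\le\ell$, let
\[
N_j(x)=\{y\in U: |\Col(x)\cap \Col(y)|\ge a_j\},
\]
evaluated in the system obtained after $j$ rounds. Note that $y=x$ is allowed.

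\begin{algorithm}
\caption{$\textsc{Compress}(\Gamma)$}\label{alg:compress}
\DontPrintSemicolon
\KwIn{A system $\Gamma$ of congestion at most $M$.}
\KwOut{A smaller system. The lists $L(x)$ are recorded on the side.}
$L(x)\gets\emptyset$ for all $x\in U$\;
\For{$j\gets0$ \KwTo $\ell-1$}{
  Compute $\delta$, the orders and the sets $N_j(x)$ for the current system\;
  \ForEach{$x\in U$ and color $c$ with $|N_j(x)\cap R_c|\ge\theta_j/(f+1)$}{
     Add $c$ to $L(x)$\label{lne:list}\;
  }
  \ForEach{color $c$ and $z\in R_c$ with $\delta(z,c)<\infty$}{
     $Y(z,c)\gets\{y\in R_c:\text{ at least $fa_j$ colors of $\Col(y)$ precede $c$ at $z$}\}$\;
  }
  For all $c$ and $z\in R_c$ at once, remove $z$ from $R_c$ if $\delta(z,c)=\infty$ or $|Y(z,c)|\ge\theta_j$\;
}
\Return the current system\;
\end{algorithm}

\begin{invariant}\label{inv:similar}
For all $0\le j\le\ell$ and $z\in U$, we have $|N_j(z)|<n/K^j$.
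\end{invariant}
\begin{proof}
For $j=0$ this holds since $|U|<n$. Consider round $j$, and write $\Col$ and $\Col'$ for the color sets before and after it.

Let $y\in N_{j+1}(z)$. The set $A=\Col'(z)\cap\Col'(y)$ has at least $fa_j+1$ colors. They all appear in the order at $z$ computed in this round, because $z$ stayed in their regions. Let $c$ be the last of them in that order. Then $y\in R_c$, and the other colors of $A$ lie in $\Col(y)$ and precede $c$. Hence $y\in Y(z,c)$. This shows that
\[
N_{j+1}(z)\subseteq\bigcup_{c\in\Col'(z)}Y(z,c).
\]
The union has at most $M$ terms. Each has fewer than $\theta_j$ elements, since $z$ stayed in $R_c$. So $|N_{j+1}(z)|<M\theta_j=n/K^{j+1}$.
\end{proof}

\begin{lemma}\label{lem:compress}
On a system of congestion at most $M$, the procedure $\textsc{Compress}$ ensures that
\begin{enumerate}
\item the returned system has congestion at most $\tau$,
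\item every list has at most $\ell(f+1)KM^2$ colors, and
\item the lists cover every scenario whose depth decreases.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $K^\ell\ge n$, Invariant \ref{inv:similar} shows that $N_\ell(z)$ is empty. In particular $z\notin N_\ell(z)$, which means $|\Col(z)|<a_\ell\le\tau$ at the end. This is property 1.

In round $j$ we have
\[
\sum_c|N_j(x)\cap R_c|=\sum_{y\in N_j(x)}|\Col(y)|\le \frac{Mn}{K^j}.
\]
Each color added to $L(x)$ contributes at least $\theta_j/(f+1)$ to this sum. So the round adds at most $(f+1)KM^2$ colors, which gives property 2.

For property 3, suppose that the depth of a scenario $I$ of color $c$ decreases in round $j$. Then the round removes from $R_c$ a vertex $z$ of the suffix of $P_I$ that lay in $R_c$. Lemma \ref{lem:block} applies to $z$ at the start of the round. It shows that $\delta(z,c)$ is finite, so $z$ was removed because $|Y(z,c)|\ge\theta_j$.

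We claim that each $y\in Y(z,c)$ lies in $N_j(x)$ for some terminal $x$ of $I$. If $j=0$, the source will do, as $N_0(x)=U$ for all $x$. If $j\ge1$, then at least $fa_j\ge1$ colors of $\Col(y)$ precede $c$ at $z$. By Lemma \ref{lem:block}, each of them lies in $\Col(x)$ for one of the at most $f$ blockers $x$. Thus one blocker $x$ satisfies $|\Col(x)\cap\Col(y)|\ge a_j$, as claimed.

There are at most $f+1$ terminals, and $Y(z,c)\subseteq R_c$. Hence some terminal $x$ has $|N_j(x)\cap R_c|\ge\theta_j/(f+1)$, and line \ref{lne:list} adds $c$ to $L(x)$.
\end{proof}

\subsection{Extending Regions to Entire Paths}

Algorithm \ref{alg:extend} combines the two procedures. A call of \emph{level} $i$ tries to increase all depths by $K^i$. Let $\Gamma_{\mathrm{init}}$ be the system with $R_c=\{c\}$ for every color $c$. We compute
\[
\Gamma^*=\textsc{Extend}(\Gamma_{\mathrm{init}},\ell).
\]
This computation is deterministic. Each call works on its own copy of its input and ends with one invocation of \textsc{Compress}. We refer to the lists of that invocation as the \emph{lists of the call}.

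\begin{algorithm}
\caption{$\textsc{Extend}(\Gamma,i)$}\label{alg:extend}
\DontPrintSemicolon
\eIf{$i=0$}{
  $\Gamma\gets\textsc{Grow}(\Gamma)$\;
}{
  \For{$r\gets1$ \KwTo $2K$}{
     $\Gamma\gets\Gamma\cup\textsc{Extend}(\Gamma,i-1)$\;
  }
}
\Return $\textsc{Compress}(\Gamma)$\;
\end{algorithm}

\begin{lemma}\label{lem:valid}
Every input to \textsc{Grow} has congestion at most $M_0$, and every input to \textsc{Compress} has congestion at most $M$. In every input to \textsc{Extend}, all scenarios have positive depth.
\end{lemma}
\begin{proof}
We argue by induction along the execution. By Lemma \ref{lem:compress}, every call completed so far has returned a system of congestion at most $\tau$. Before it applies \textsc{Grow} or \textsc{Compress}, the current call holds the union of $\Gamma_{\mathrm{init}}$ with at most $2K$ returned systems for each active call of positive level. There are at most $\ell$ such calls, so the congestion is at most $1+2\ell K\tau=M_0$. By Lemma \ref{lem:grow}, it is at most $M$ after \textsc{Grow}. Finally, every input to \textsc{Extend} contains $\Gamma_{\mathrm{init}}$, in which all depths are positive.
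\end{proof}

A call of level $i$ with input $\Gamma$ and output $\Gamma'$ \emph{advances} a scenario $I$ if
\[
\depth_{\Gamma'}(I)\ge\depth_\Gamma(I)+K^i.
\]
This includes every case in which $\depth_{\Gamma'}(I)=\infty$. A \emph{random branch} from a call starts at that call and repeatedly moves to a uniformly random one of the $2K$ recursive calls, until it reaches level $0$.

\begin{lemma}\label{lem:branch}
Suppose that a call of level $i$ does not advance $I$. Then, with probability at least $2^{-i}$, a random branch from it contains a call whose lists cover $I$.
\end{lemma}
\begin{proof}
We use induction on $i$. Let $d$ be the depth of $I$ in the input, and let $d'$ be its depth just before the final \textsc{Compress}.

Suppose first that $d'\ge d+K^i$. As the call does not advance $I$, the final \textsc{Compress} decreases its depth. By Lemma \ref{lem:compress}, the lists of the call itself cover $I$, and this call is on every branch. By Lemmas \ref{lem:grow} and \ref{lem:valid}, this case always applies when $i=0$.

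Otherwise $i\ge1$ and $d'<d+K^i$. The depth of $I$ never decreases during the loop, and each recursive call that advances $I$ increases it by at least $K^{i-1}$. So fewer than $K$ of the $2K$ recursive calls advance $I$. With probability at least $1/2$, the branch moves to one that does not, and the induction hypothesis applies there.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lists}]
Choose $b=\lceil2^\ell(3f+\gamma+2)\ln n\rceil$ independent random branches from the top call. The final list of $x$ is the union of its color set in $\Gamma^*$ and its lists in all calls on these branches. By Lemma \ref{lem:compress}, its size is at most
\[
\tau+b(\ell+1)\cdot\ell(f+1)KM^2\le\Lambda .
\]

Fix a scenario $I$. If the top call advances $I$, then $\depth_{\Gamma^*}(I)>K^\ell\ge n$, so this depth is infinite. The source of $I$ then lies in the region of its color, and $I$ is covered. Otherwise, by Lemma \ref{lem:branch}, $I$ is left uncovered with probability at most $(1-2^{-\ell})^b\le n^{-3f-\gamma-2}$. There are at most $n(n^2+1)^f\le n^{3f+1}$ scenarios, so a union bound gives the claimed probability.

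It remains to bound the time. In a system of congestion at most $M$ we have $\sum_c|R_c|\le nM$. For one color $c$, we run Dijkstra's algorithm towards $c$ in $G[R_c]$ and then scan the edges entering $R_c$. This gives all values $\delta(z,c)$ in time $O(n|R_c|+n)$; they are all infinite if $c\notin R_c$. So $\delta$ and the orders take $O(n^2(M+\log n))$ time.

The numbers $|N_j(x)\cap R_c|$ and $|Y(z,c)|$ are obtained by spending $O(M^2)$ time on each pair of vertices. Hence a call takes $n^2\Lambda$ time apart from its recursive calls. Since $K\le2n^{1/\ell}$, the number of calls is at most $2(2K)^\ell\le2\cdot4^\ell n$. The total is $n^3\Lambda$.
\end{proof}

\section{Efficient Data Structures}

We apply Lemma \ref{lem:lists} to every target $v$. We write $L_v(x)$ for the resulting lists and put $L_v(v)=\emptyset$. This takes $n^4\Lambda$ time, and the lists occupy $n^2\Lambda$ words. With probability at least $1-n^{-\gamma}$, they cover all scenarios of all targets. We assume this from now on. No further randomness is used.

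\subsection{Sparse Subgraphs for Sources and Failures}\label{sec:subgraphs}

Let $H_x$ consist of the edges $(c,v)$ with $v\in V$ and $c\in L_v(x)$. Its in-degrees are at most $\Lambda$.

\begin{proof}[Proof of Theorem \ref{thm:subgraphs}]
Fix $s$ and $D$. For each $v\ne s$ that $s$ reaches in $G\setminus D$, let $\pi(v)$ be the color of the scenario $(s,D)$ for the target $v$. This scenario is covered, so the edge $(\pi(v),v)$ belongs to $H_x$ for some $x\in V(D)\cup\{s\}$.

This edge is the last edge of a minimum-length path in $G\setminus D$. Thus the minimum length from $s$ to $v$ equals the minimum length from $s$ to $\pi(v)$ plus the length of the edge. The second coordinate of the length therefore drops by one from $v$ to $\pi(v)$, so following $\pi$ leads to $s$. The first coordinate shows that the resulting tree is a shortest path tree of $G\setminus D$.
\end{proof}

\subsection{An Output-Sensitive Batch Deletion Data Structure}

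We store the weight matrix and the distance matrix of $G$, the trees $T_s$ with parent and child pointers, and the lists $L_v(x)$. As in the algorithm of Ramalingam and Reps \cite{RR96}, a query runs Dijkstra's algorithm on the affected vertices only. That algorithm scans all in-edges of these vertices, whereas we scan only their lists.

\begin{proof}[Proof of Theorem \ref{thm:ds}]
Given $s$ and $D$, we mark the elements of $D$ in preallocated tables. Let $A$ be the set of the $k$ vertices $v$ for which $(s,v)$ is destroyed. We find $A$ by traversing the subtrees of $T_s$ rooted at deleted vertices and at the heads of deleted tree edges, skipping vertices already visited. This takes $O(f+k)$ time. Distances to vertices outside $A$ do not change.

We build an auxiliary graph on $A\setminus D$ and a new root $r$. For each $v\in A\setminus D$, we go through all $c\in\bigcup_{x\in V(D)\cup\{s\}}L_v(x)$ such that $(c,v)$ is an edge of $G\setminus D$.
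\begin{itemize}
\item If $c\in A$, we add the edge $(c,v)$.
\item If $c\notin A$ and $\dist_G(s,c)$ is finite, we add an edge $(r,v)$ of weight $\dist_G(s,c)+w(c,v)$ and remember $c$.
\end{itemize}
We then run Dijkstra's algorithm from $r$.

Every auxiliary path from $r$ to $v$ represents an $s$-to-$v$ walk of the same weight in $G\setminus D$. Conversely, suppose that $s$ reaches $v\in A$ in $G\setminus D$. Take the path to $v$ in the tree of Section \ref{sec:subgraphs}, and let $c$ be its last vertex outside $A$, which exists since $s\notin A$. All edges after $c$ come from the scanned lists, so they form an auxiliary path of weight $\dist_{G\setminus D}(s,v)$. Hence the computed distances are exact.

The parents found by Dijkstra's algorithm, with $r$ replaced by the remembered vertex, form a shortest path tree together with the old parents outside $A$. The auxiliary graph has at most $k(2f+1)\max_{v,x}|L_v(x)|$ edges. So the query takes $(k+1)\Lambda$ time, including the time to erase the marks.
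\end{proof}

Running the query for every source gives the following.

\begin{corollary}
If a batch destroys $k$ pairs in total, then all changes to the distance matrix can be computed in worst-case time $(n+k)\Lambda$, using space $n^2\Lambda$.
\end{corollary}

\subsection{Distance Labels and Edge Insertions}

The label of $x$ consists of its name, the graph $H_x$ with its weights, and the potential $p$ from Section \ref{sec:prelim}. This takes $n\Lambda$ words. If edges are to carry labels too, an edge stores the labels of its two endpoints.

\begin{proof}[Proof of Theorem \ref{thm:labels}]
Let $E^+$ be the set of inserted edges, reweighted by $p$. Let $H$ be the union of the graphs $H_x$ in the given labels. A simple shortest path from $s$ in $G'$ is divided by its edges in $E^+$ into at most $f+1$ paths of $G\setminus D$. Each of them starts at $s$ or at the head of an inserted edge. By Theorem \ref{thm:subgraphs}, applied with that vertex as the source, each can be replaced by a path in $H\setminus D$ of no larger weight. So every finite distance from $s$ in $G'$ is attained by a walk in $(H\setminus D)\cup E^+$ that uses inserted edges at most $f$ times.

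We start with estimate $0$ at $s$ and $\infty$ elsewhere, and perform $f+1$ rounds. Each round runs Dijkstra's algorithm on $H\setminus D$ from the current estimates and then relaxes the edges of $E^+$. This is valid since $H$ has non-negative weights. Every finite estimate is the weight of a walk in $G'$. After round $i$, the estimates are at most the weights of all walks in $(H\setminus D)\cup E^+$ that use inserted edges fewer than $i$ times. So the final estimates are exact. As $H$ is a union of at most $3f+1$ graphs $H_x$, the total time is $n\Lambda$.
\end{proof}

\section{Conclusion}

For $n^{o(1)}$ failures in a real-weighted directed graph, we have determined up to subpolynomial factors the time and space needed to restore a shortest path tree, and the size of exact distance labels. The common reason is that the last edge of a new shortest path can be narrowed down to a few candidates by looking at the source or at a single failure.

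Several questions remain. The first is whether a single distance can be returned in time $n^{o(1)}$ from space $n^{2+o(1)}$, even for constant $f\ge3$. The second is whether the preprocessing can be made deterministic, or reduced to time $n^{3+o(1)}$. Finally, Theorem \ref{thm:lower} concerns only unions of subgraphs with $f\ge\log n$. It leaves room for polylogarithmic overhead when $f$ is constant, and for overhead $\mathrm{poly}(f,\log n)$ in data structures of a different form.

\begin{thebibliography}{DTCR08}
\small
\bibitem[ACK17]{ACK17} I. Abraham, S. Chechik, S. Krinninger. Fully dynamic all-pairs shortest paths with worst-case update-time revisited. SODA 2017.
\bibitem[BCR16]{BCR16} S. Baswana, K. Choudhary, L. Roditty. Fault tolerant subgraph for single source reachability: generic and optimal. STOC 2016.
\bibitem[BGPV17]{BGPV17} G. Bodwin, F. Grandoni, M. Parter, V. Vassilevska Williams. Preserving distances in very faulty graphs. ICALP 2017.
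\bibitem[BK09]{BK09} A. Bernstein, D. Karger. A nearly optimal oracle for avoiding failed vertices and edges. STOC 2009.
\bibitem[BP21]{BP21} G. Bodwin, M. Parter. Restorable shortest path tiebreaking for edge-faulty graphs. PODC 2021.
\bibitem[BS19]{BS19} J. van den Brand, T. Saranurak. Sensitive distance and reachability oracles for large batch updates. FOCS 2019.
\bibitem[CZ23]{CZ23} S. Chechik, T. Zhang. Faster deterministic worst-case fully dynamic all-pairs shortest paths via decremental hop-restricted shortest paths. SODA 2023.
\bibitem[DG24]{DG24} D. Dey, M. Gupta. Nearly optimal fault tolerant distance oracle. STOC 2024.
\bibitem[DI04]{DI04} C. Demetrescu, G. F. Italiano. A new approach to dynamic all pairs shortest paths. J. ACM, 2004.
\bibitem[DP09]{DP09} R. Duan, S. Pettie. Dual-failure distance and connectivity oracles. SODA 2009.
\bibitem[DR22]{DR22} R. Duan, H. Ren. Maintaining exact distances under multiple edge failures. STOC 2022.
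\bibitem[DTCR08]{DTCR08} C. Demetrescu, M. Thorup, R. A. Chowdhury, V. Ramachandran. Oracles for distances avoiding a failed node or link. SIAM J. Comput., 2008.
\bibitem[GPPR04]{GPPR04} C. Gavoille, D. Peleg, S. P\'erennes, R. Raz. Distance labeling in graphs. J. Algorithms, 2004.
\bibitem[HLRS26]{HLRS26} B. Haeupler, Y. Long, A. Roeyskoe, T. Saranurak. A constant-approximation distance labeling scheme under polynomially many edge failures. arXiv:2604.01829.
\bibitem[HT26]{HT26} K. Harada, T. Terao. A simple optimal algorithm for directed multi-failure replacement paths. arXiv:2611.29061.
\bibitem[Joh77]{Joh77} D. B. Johnson. Efficient algorithms for shortest paths in sparse networks. J. ACM, 1977.
\bibitem[KS23]{KS23} A. Karczmarz, P. Sankowski. Sensitivity and dynamic distance oracles via generic matrices and Frobenius form. FOCS 2023.
\bibitem[KT00]{KT00} J. Katz, L. Trevisan. On the efficiency of local decoding procedures for error-correcting codes. STOC 2000.
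\bibitem[Lon26]{Long26} Y. Long. Vertex-failure distance oracles and labeling schemes: compact and constant-approximate. arXiv:2610.02016.
\bibitem[Mao24]{Mao24} X. Mao. Fully dynamic all-pairs shortest paths: likely optimal worst-case update time. STOC 2024.
\bibitem[PW20]{PW20} M. Probst Gutenberg, C. Wulff-Nilsen. Fully-dynamic all-pairs shortest paths: improved worst-case time and space bounds. SODA 2020.
\bibitem[RR96]{RR96} G. Ramalingam, T. Reps. On the computational complexity of dynamic graph problems. Theoret. Comput. Sci., 1996.
\bibitem[Tho05]{Tho05} M. Thorup. Worst-case update times for fully-dynamic all-pairs shortest paths. STOC 2005.
\bibitem[WY13]{WY13} O. Weimann, R. Yuster. Replacement paths and distance sensitivity oracles via fast matrix multiplication. ACM Trans. Algorithms, 2013.
\end{thebibliography}

\appendix
\section{Proof of Theorem \ref{thm:lower}}

As in the lower bound of \cite{BCR16}, we force a path down a tree by deleting the siblings of its vertices. We overlap many trees so that no single deleted vertex reveals where the path ends. This resembles the way in which a single query of a smooth local decoder hides the decoded position \cite{KT00}.

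\paragraph{The graph.} Let $q$ be the power of two with $\sqrt f/2<q\le\sqrt f$, and let $d$ be the largest integer with $4q^{d(d+1)}\le n$. Then $d^2\le\log n\le f$, so $dq\le f$. Also $q\le n^{1/100}$, so $d\ge9$ for large $n$.

For $0\le i\le d$, level $i$ has a vertex $(y;a_1,\dots,a_i)$ for every point $y\in\mathbb F_q^d$ and all linearly independent $a_1,\dots,a_i\in\mathbb F_q^d$. If $i\ge1$, this vertex has edges to the $q$ vertices
\[
(y+\lambda a_i;\,a_1,\dots,a_{i-1}),\qquad\lambda\in\mathbb F_q .
\]
The levels contain at most $2q^{d(d+1)}\le n/2$ vertices. We call the remaining vertices \emph{targets}, and add an edge from every vertex of level $0$ to every target.

\paragraph{A random batch.} Choose a point $u$, an ordered basis $a_1,\dots,a_d$ and scalars $\lambda_1,\dots,\lambda_d$, uniformly and independently. Put $y_0=u$ and $y_i=y_{i-1}+\lambda_ia_i$. The source is $s=(y_d;a_1,\dots,a_d)$, and $D$ consists of the $d(q-1)\le f$ vertices
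\[
x_{i,\mu}=(y_{i-1}+\mu a_i;\,a_1,\dots,a_{i-1}),\qquad 1\le i\le d,\quad \mu\in\mathbb F_q\setminus\{0\}.
\]
The only surviving out-neighbor of $(y_i;a_1,\dots,a_i)$ is $(y_{i-1};a_1,\dots,a_{i-1})$. So $u$ is the only vertex of level $0$ that $s$ reaches in $G\setminus D$. Consequently, each of the at least $n/2$ edges from $u$ to a target must belong to $H_s$ or to some $H_{x_{i,\mu}}$.

\paragraph{No single vertex predicts $u$.} The vector $y_d-u$ is uniform and independent of $u$ and of the basis. Hence $u$ is uniform conditioned on $s$.

Now fix $i$ and $\mu\ne0$. The first component of $x_{i,\mu}$ is $u+g$, where
\[
g=\lambda_1a_1+\dots+\lambda_{i-1}a_{i-1}+\mu a_i .
\]
As $u$ is uniform, $u+g$ is independent of the basis and the scalars. Given $a_1,\dots,a_{i-1}$, the vector $g$ is uniform outside their span, a set of at least $q^d/2$ points. So, conditioned on $x_{i,\mu}$, the point $u$ takes each value with probability at most $2q^{-d}$.

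\paragraph{Counting edges.} Let $h$ be the largest number of edges in any $H_x$. If $x$ is $s$ or one of the $x_{i,\mu}$, then the expected number of edges of $H_x$ that leave $u$ is at most $2hq^{-d}$. Therefore $n/2\le(f+1)\cdot2hq^{-d}$. Since $f+1\le4q^2$, this gives
\[
h\ge nq^{d-2}/16 .
\]
By the maximality of $d$, we have $(d+2)^2\log q>\log n-2$. Together with $d\ge9$ and $\log q=\Theta(\log f)$, this yields $(d-2)\log q=\Omega(\sqrt{\log n\log f})$, which proves the theorem. \qed

\end{document}
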